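# Exact tail asymptotics and rare event simulation for stochastic fixed point equations on the lattice

Claude

*Autonomous unpublished manuscript*

**Abstract.** Spatial models of volatility, wealth and disordered media lead to a random field $V$ on $\mathbb Z^d$ satisfying $V\overset{\mathcal D}{=}f(V)$, where $f(v)(x)=A(x)\max\{Pv(x),D(x)\}+B(x)$, $P$ is a local average, and the coefficients are nonnegative and i.i.d. over the sites. For $\mathbf E[A]\le1$, we prove the Kesten–Goldie law $\mathbf P\{V(0)>u\}\sim Cu^{-\xi}$ for this infinite system. No density or nonarithmeticity condition is needed. In particular, the partition function of the directed polymer has an exact Pareto tail throughout the weak disorder phase, where the tail was previously known up to constants. We also identify the shifted measure that governs the rare event. When $\mathbf E[A]<1$, we give an algorithm that estimates the tail probability with vanishing relative error at polylogarithmic cost, without knowledge of $\xi$.

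## 1. Introduction

This paper determines the tail of the solution to the infinite system of stochastic fixed point equations (SFPEs)

$$V\overset{\mathcal D}{=}f(V),\qquad f(v)(x)=A(x)\max\{Pv(x),D(x)\}+B(x),\quad x\in\mathbb Z^d. \tag{1.1}$$

Here $P$ is the transition operator of a random walk, and the triples $(A(x),B(x),D(x))$ are i.i.d. Such systems describe spatial ARCH processes and wealth exchange models of the type introduced by Bouchaud and Mézard (2000). When $B=D=0$, they describe the directed polymer in a random environment [Comets (2017)].

If $P$ is the identity, then (1.1) is Letac's model E. By the work of Kesten (1973) and Goldie (1991), if $\log A$ is nonarithmetic and suitable moment and nondegeneracy conditions hold, then

$$\lim_{u\to\infty}u^\xi\,\mathbf P\{V>u\}=C\in(0,\infty). \tag{1.2}$$

Collamore, Diao and Vidyashankar (2014) showed how to estimate this probability efficiently. They shift the driving measure until a first passage time and use the original measure afterward, and they ask how far the method extends to more general recursions.

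The theory has since been developed in two directions. For finitely many coupled equations, see Kesten (1973), Guivarc'h and Le Page (2016) and Collamore and Mentemeier (2018). For equations on trees, see Guivarc'h (1990), Liu (2000) and Jelenković and Olvera-Cravioto (2012). Simulation on trees is treated by Collamore, Vidyashankar and Xu (2013) and Basrak et al. (2022). The first direction relies on compactness of the space of directions, and the second on independence of subtrees. Neither property holds on the lattice.

The closest result for the lattice is due to Junk and Lacoin (2025). They proved that the tail of the polymer partition function in weak disorder lies between two constant multiples of $u^{-\xi}$. To our knowledge, the existence of the limit (1.2) has remained open.

The purpose of this article is to prove (1.2) for (1.1), including the polymer, and to give an efficient estimator. We work with a dual Markov chain of mass profiles, and the proof has three parts.

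1. We construct a $\xi$-homogeneous harmonic function $h$ of the profile. It replaces the factor $A^\xi$ in the scalar change of measure.
2. We show that $h$ is small on profiles that are spread out. Under the shifted measure, the profile is therefore localized at first passage times. This replaces compactness.
3. We show that every localized profile can be steered close to one fixed profile, with a prescribed size. Two copies of the chain can then be coupled.

The coupling is indexed by level rather than time, so it needs neither a spectral gap nor a positive drift for the shifted chain. For the polymer, the order of magnitude of the tail, an overshoot estimate and localization at passage times already appear in Junk and Lacoin (2025). We prove the versions needed here from the beginning.

## 2. The algorithm and a statement of the main results

### 2.1. Background: The backward sequence and its dual

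Let $d\ge1$, and let $p$ be a symmetric, finitely supported probability on $\mathbb Z^d$ with $p(0)<1$. Set $Pv(x)=\sum_yp(y-x)v(y)$ and $p_n=P^n\delta_0$. Let $(A_n(x),B_n(x),D_n(x))$, $n\ge1$, $x\in\mathbb Z^d$, be i.i.d. copies of $(A,B,D)$, and let $\mathfrak F_n$ be generated by those with time index at most $n$. Put $\widetilde B=AD+B$ and $a=\mathbf E[A]$. We assume throughout:

**(H₀)** $A>0$, $B\ge0$, $D\ge0$, $\widetilde B\le c_0(1+A)$ for a constant $c_0$, and $\mathbf E[A+\widetilde B]=1$.

Thus either $a=1$ and $B=D=0$, or $a<1$. In the second case, the last condition only fixes the unit in which $V$ is measured.

Let $f_n$ be the map (1.1) with the coefficients of time $n$, and let $\tilde f_n(v)=A_nPv+\widetilde B_n$. For $v\ge0$, we have $A_nPv\le f_n(v)\le\tilde f_n(v)$. Define the backward sequences

$$V_n=f_1\circ\dots\circ f_n(\mathbf 1),\qquad Z_n=\tilde f_1\circ\dots\circ\tilde f_n(\mathbf 1).$$

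Then $V_n\le Z_n$, and $Z_n(x)$ is a nonnegative mean-one martingale, with limit $Z(x)$. If $a=1$, then $V_n=Z_n$. If $a<1$, then $|f_n(v)-f_n(w)|\le A_nP|v-w|$ gives $\mathbf E|V_{n+1}(x)-V_n(x)|\le2a^n$. In both cases $V=\lim V_n$ exists a.s. Write $V^{(n)}$ for the same field built from the coefficients after time $n$. Then $V=f_1(V^{(1)})$, so $V$ solves (1.1).

A *profile* is a nonzero, finitely supported function $\mu:\mathbb Z^d\to[0,\infty)$. We write $|\mu|$ for the $\ell^1$ norm and $\langle\mu,v\rangle=\sum_x\mu(x)v(x)$. A *state* is a pair $s=(\mu,b)$ with $b\ge0$, and $|s|=|\mu|+b$. The *dual sequence* is the Markov chain $s_n=(\mu_n,b_n)$ given by

$$\mu_n=P(A_n\mu_{n-1}),\qquad b_n=b_{n-1}+\langle\mu_{n-1},\widetilde B_n\rangle. \tag{2.1}$$

We write $\mathbf P_s$ when $s_0=s$, and $\mathbf P_\mu$ when $s_0=(\mu,0)$. Set

$$M_n=|s_n|=b_0+\langle\mu_0,Z_n\rangle,\qquad M^*=\sup_nM_n,\qquad T_u=\inf\{n\ge0:M_n>u\}.$$

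Let $M_\infty=\lim M_n$. Under $\mathbf P_\mu$, the bounds on $f_n$ give

$$\langle\mu_n,V^{(n)}\rangle\le\langle\mu,V\rangle\le\langle\mu_n,V^{(n)}\rangle+b_n,\qquad \langle\mu,V\rangle\le M_\infty. \tag{2.2}$$

Finally, let $W_n(x)$ be the value of $|\mu_n|$ when $\mu_0=\delta_x$. For a general initial profile, $|\mu_n|=\langle\mu_0,W_n\rangle$. We abbreviate $W_n=W_n(0)$ when only its law matters.

### 2.2. Asymptotic estimates

Let $\xi=\sup\{r\ge1:\mathbf E[Z(0)^r]<\infty\}$.

**Hypotheses.**

**(H₁)** $\mathbf E[Z(0)]=1$, that is, $\{Z_n(0)\}$ is uniformly integrable.

**(H₂)** $\xi<\infty$, and $\mathbf E[A^q]<\infty$ for some $q>\max\{2,\xi\}$.

Hypothesis (H₁) is automatic if $a<1$, since then $\mathbf E[b_n]\uparrow1$ under $\mathbf P_{\delta_0}$. If $a=1$, it is the weak disorder condition; see Section 4.1.

If all moments of $A$ are finite, then (H₂) holds whenever $\mathbf P\{A>1\}>0$. Indeed, choose $a_1>1$ with $\pi=\mathbf P\{A\ge a_1\}>0$. Choose a box $\mathcal B$ in which the walk stays for $n$ steps with probability at least $ca_1^{-n/2}$. Then $\mathbf E[Z_n(0)^r]\ge\pi^{n|\mathcal B|}(ca_1^{n/2})^r$, which is unbounded in $n$ for large $r$.

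Note that (H₂) forces $A$ and $A+\widetilde B$ to be nonconstant, since otherwise $Z(0)$ is bounded.

**Theorem 2.1.** *Assume (H₀)–(H₂). Then $\xi>1$, and $\xi$ is a zero of $\Lambda(r)=\lim_n n^{-1}\log\mathbf E[W_n^r]$. There is a function $h$ on profiles with*

$$\|\mu\|_\infty^\xi\le h(\mu)\le|\mu|^\xi,\qquad h(\mu)=\mathbf E_\mu[h(\mu_1)],$$

*and there are constants $C,C^*\in(0,\infty)$, such that the following hold for every profile $\mu$.*

*(i) As $u\to\infty$,*

$$u^\xi\,\mathb{}\mathbf P\{\langle\mu,V\rangle>u\}\to Ch(\mu),\qquad u^\xi\,\mathbf P_\mu\{M^*>u\}\to C^*h(\mu).$$

*In particular, $\mathbf P\{V(0)>u\}\sim Cu^{-\xi}$.*

*(ii) For each $n$, the law on $\mathfrak F_n$ conditional on $\{\langle\mu,V\rangle>u\}$ converges in total variation to the shifted measure $\mathbf P^h_\mu$, defined by*

$$\frac{d\mathbf P^h_\mu}{d\mathbf P_\mu}\bigg|_{\mathfrak F_n}=\frac{h(\mu_n)}{h(\mu)}. \tag{2.3}$$

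**Remark 2.1.** If $a<1$, then $\Lambda(1)<0$. By convexity, $\xi$ is then the only zero of $\Lambda$ in $(1,q]$. Part (ii) says that (2.3) is the limit of the zero-variance importance sampling measure.

### 2.3. The algorithm

Neither $\xi$ nor $h$ is explicit, so we use splitting on the dual sequence in place of (2.3). A *particle* is the array of coefficients at the points $(j,x)$ with $1\le j\le m$ and $p_{j-1}(x)>0$, where $m$ is its current time. This array determines $s_m$, started from $(\delta_0,0)$, and also $V_m(0)$.

**Splitting algorithm using the dual sequence.** The input is a level $u\ge2$, a horizon $n$ and a population size $K$. Set $J=\lceil\log_2u\rceil$ and $v_j=2^{j-J}u$. Stage $0$ has one survivor, the empty array.

1. For $j=1,\dots,J$, repeat the following $K$ times independently. Copy a uniformly chosen survivor of stage $j-1$, and extend it with fresh coefficients until $M_m>v_j$ or $m=n$. It survives if $M_m>v_j$.
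2. At stage $J+1$, make $K$ copies in the same way and extend each to time $n$. A copy survives if $V_n(0)>u$.
3. Return $\mathcal E_u=\prod_{j=1}^{J+1}(K_j/K)$, where $K_j$ is the number of survivors of stage $j$. If some $K_j$ is zero, stop and return $0$.

The number of operations is $O(KJn^{d+1})$.

### 2.4. Consistency and efficiency of the algorithm

**Theorem 2.2.** *Assume (H₀)–(H₂) with $q\ge2\xi$. There is a constant $\Theta$ such that, for all $u\ge2$, $n\ge1$ and $K\ge J$,*

$$\mathbf E[\mathcal E_u]=\mathbf P\{V_n(0)>u\},\qquad \operatorname{Var}(\mathcal E_u)\le\Theta\,\frac{\log u}{K}\,u^{-2\xi}.$$

*If $a<1$ and $n=K=\lceil(\log u)^2\rceil$, then $\mathcal E_u/\mathbf P\{V(0)>u\}\to1$ in $L^2$ as $u\to\infty$. The cost is $O((\log u)^{2d+5})$.*

**Remark 2.2.** For $a=1$, we do not bound the horizon needed to remove the bias. We also do not treat $a>1$ or signed coefficients, and we obtain no rate of convergence in Theorem 2.1.

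## 3. Proofs of the a priori estimates

Assume (H₀)–(H₂). The letters $c$ and $\Theta$ denote positive finite constants, depending only on the model, which may change from line to line. For i.i.d. centered variables $Y_x\in L^q$, the Marcinkiewicz–Zygmund and Minkowski inequalities give

$$\mathbf E\Big|\sum_xw(x)Y_x\Big|^q\le\Theta\|w\|_2^q. \tag{3.1}$$

We begin with the overshoot. The argument for the last assertion of the lemma follows an idea of Junk (2022).

**Lemma 3.1.** *Let $\varphi_u(w)=q\int_0^w\min\{y,2u\}^{q-1}dy$. If $|s|\le u$, then*

$$\mathbf E_s[M_{T_u}^q]+\sum_{n\ge0}\mathbf E_s\big[\|\mu_n\|_2^q;\,n<T_u\big]\le\Theta\,\mathbf E_s[\varphi_u(M_\infty)]<\infty. \tag{3.2}$$

*Moreover, $\xi>1$ and $\mathbf E[Z(0)^\xi]=\infty$.*

*Proof.* Write $T=T_u$, $\sigma_n=\|\mu_n\|_2$, and

$$\Delta_n=M_{n+1}-M_n=\sum_x\mu_n(x)\big(A_{n+1}(x)+\widetilde B_{n+1}(x)-1\big).$$

Given $\mathfrak F_n$, this variable is centered, its variance is a positive constant times $\sigma_n^2$, and its $q$th absolute moment is at most $\Theta\sigma_n^q$. Since $q>2$, Hölder's inequality gives $\mathbf P\{|\Delta_n|\ge c\sigma_n\mid\mathfrak F_n\}\ge c$.

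On $\{n<T\}$, we have $\sigma_n\le M_n\le u$. The function $\varphi_u$ is convex and equals $w^q$ on $[0,2u]$. Hence

$$\varphi_u(M_{n+1})-\varphi_u(M_n)-\varphi_u'(M_n)\Delta_n\ge c\min\{|\Delta_n|,u\}^q.$$

The conditional mean of the right side is at least $c\sigma_n^q$. Summing over $n$, and using Jensen's inequality with (H₁), bounds the series in (3.2). Next,

$$M_T^q\le\Theta\Big(\varphi_u(M_T)+\sum_{n<T}|\Delta_n|^q\Big),$$

which gives the bound on the first term. The right side of (3.2) is finite because $\varphi_u$ grows linearly.

Now suppose that $\mathbf E[Z(0)^r]<\infty$ for some $r\in[1,q)$, and start from $\delta_0$. Then

$$\mathbf E[M_{T_u}^r;T_u<\infty]\le\mathbf E[M_\infty^r;T_u<\infty]\to0\qquad(u\to\infty).$$

Fix $u\ge1$ for which the left side is less than one. By (3.2) and dominated convergence, $\theta=\mathbf E[M_{T_u}^{r'};T_u<\infty]<1$ for some $r'\in(r,q)$. Minkowski's inequality gives $\mathbf E_s[M_m^{r'}]\le|s|^{r'}\mathbf E[Z_m(0)^{r'}]$, and the last expectation increases with $m$. The strong Markov property therefore yields

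$$\mathbf E[Z_n(0)^{r'}]\le u^{r'}+\theta\,\mathbf E[Z_n(0)^{r'}].$$

Thus $\xi\ge r'>r$. Taking $r=1$ shows that $\xi>1$, and taking $r=\xi$ shows that $\mathbf E[Z(0)^\xi]$ cannot be finite. ∎

The next construction is an infinite-dimensional counterpart of the eigenfunctions used by Kesten (1973) and Guivarc'h and Le Page (2016).

**Lemma 3.2.** *We have $\Lambda(\xi)=0$. There is a function $N$ on profiles that is increasing, subadditive, homogeneous of degree one and translation invariant, with $N(\delta_0)=1$, such that $h=N^\xi$ satisfies $h(\mu)=\mathbf E_\mu[h(\mu_1)]$. Consequently,*

$$\|\mu\|_\infty\le N(\mu)\le|\mu|,\qquad|N(\mu)-N(\nu)|\le|\mu-\nu|. \tag{3.3}$$

*Proof.* For $r\in[1,q]$, Minkowski's inequality gives $\mathbf E_\mu[|\mu_n|^r]\le|\mu|^r\mathbf E[W_n^r]$. So $\mathbf E[W_n^r]$ is submultiplicative, and $\Lambda(r)=\inf_nn^{-1}\log\mathbf E[W_n^r]$. The function $\Lambda$ is finite and convex on $[1,q]$. Also,

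$$\|W_n\|_{L^r}\le\|Z_n(0)\|_{L^r}\le\|W_n\|_{L^r}+\|\widetilde B\|_{L^r}\sum_{j<n}\|W_j\|_{L^r}.$$

Hence $\Lambda\le0$ on $[1,\xi)$ and $\Lambda\ge0$ on $(\xi,q]$. By continuity $\Lambda(\xi)=0$, and so $\mathbf E[W_n^\xi]\ge1$ for all $n$.

For $t\in(0,1)$, put

$$S_t=\sum_{n\ge0}t^n\mathbf E[W_n^\xi],\qquad h_t(\mu)=S_t^{-1}\sum_{n\ge0}t^n\mathbf E[\langle\mu,W_n\rangle^\xi].$$

Then $S_t<\infty$, and $S_t\to\infty$ as $t\uparrow1$. Each $h_t^{1/\xi}$ is increasing, subadditive, homogeneous, translation invariant and equal to one at $\delta_0$. These properties imply (3.3). The functions $h_t^{1/\xi}$ are thus uniformly Lipschitz on a separable space, so they converge pointwise along some sequence $t\uparrow1$. Call the limit $N$. Finally,

$$h_t(\mu)=S_t^{-1}|\mu|^\xi+t\,\mathbf E_\mu[h_t(\mu_1)],$$

and dominated convergence gives harmonicity. ∎

We fix this $h$, and define $\mathbf P^h_s$ by (2.3) for every initial state. The following bound uses the good-$\lambda$ method of Burkholder and Gundy (1970).

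**Lemma 3.3.** *For every state $s=(\mu,b)$ and every $u>0$,*

$$\mathbf P_s\{M^*>u\}\le\Theta\big(h(\mu)u^{-\xi}+|s|^qu^{-q}\big), \tag{3.4}$$

$$\mathbf P_s\{M^*>u\}\le\Theta|s|^\xi u^{-\xi}. \tag{3.5}$$

*If $u\ge|s|$, then*

$$\mathbf E_s[M_{T_u}^q]\le\Theta|s|^\xi u^{q-\xi}. \tag{3.6}$$

*Proof.* Let $\mu^*=\sup_n\|\mu_n\|_\infty$. Since $h(\mu_n)$ is a nonnegative martingale, (3.3) gives

$$\mathbf P_s\{\mu^*>w\}\le h(\mu)w^{-\xi}. \tag{3.7}$$

We reveal the coefficients one point at a time. List the points $(n,x)$ with $\mu_{n-1}(x)>0$ in order of increasing $n$. This list is deterministic because $A>0$. Let $\mathfrak G_k$ be generated by the coefficients at the first $k$ points. Put $L_k=\mathbf E_s[M_\infty\mid\mathfrak G_k]$ and $L^*=\sup_kL_k$, so that $L^*\ge M^*$.

If the $k$th point is $(n,x)$, then

$$L_k-L_{k-1}\le\mu_{n-1}(x)\big(A_n(x)+\widetilde B_n(x)\big)\le\Theta\mu^*. \tag{3.8}$$

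Here we used (H₀) and the inequality $\mu_n(x+y)\ge p(y)A_n(x)\mu_{n-1}(x)$.

For $z=(n,x)$, let $\mathcal Z(z)$ be the copy of $Z(x)$ built from the coefficients at times $n,n+1,\dots$. After $k$ points have been revealed, the remaining mass forms a $\mathfrak G_k$-measurable function $\nu_k\ge0$ on the unrevealed points of at most two consecutive times. It satisfies $\|\nu_k\|_\infty\le\mu^*$, $|\nu_k|\le L_k$, and

$$M_\infty-L_k=\sum_z\nu_k(z)(\mathcal Z(z)-1).$$

The variables $\mathcal Z(z)$ in this sum are jointly independent of $\mathfrak G_k$. Replace each by its $m$-step approximation. By (H₁), the $L^1$ error for each is some $\varepsilon_m\to0$. The approximations have mean one, finite variance and a finite range of dependence. Therefore

$$\mathbf E_s\big[|M_\infty-L_k|\,\big|\,\mathfrak G_k\big]\le\varepsilon_m|\nu_k|+\Theta_m\big(|\nu_k|\,\|\nu_k\|_\infty\big)^{1/2}. \tag{3.9}$$

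Let $u\ge|s|$, and let $\tau$ be the first $k$ with $L_k>u$. For small $\delta$, (3.8) shows that $\{\tau<\infty,\ \mu^*\le\delta u\}$ is contained in the $\mathfrak G_\tau$-measurable event

$$\{\tau<\infty,\ L_\tau\le3u/2,\ \|\nu_\tau\|_\infty\le\delta u\}.$$

On this event, Doob's inequality and (3.9) give

$$\mathbf P_s\{L^*>2u\mid\mathfrak G_\tau\}\le3\varepsilon_m+3\Theta_m\sqrt\delta.$$

Choose $m$, and then $\delta$, so that the right side is at most $2^{-q}$. Together with (3.7), this gives

$$\mathbf P_s\{L^*>2u\}\le2^{-q}\,\mathbf P_s\{L^*>u\}+h(\mu)(\delta u)^{-\xi},\qquad u\ge|s|.$$

Since $q>\xi$, iteration from $u=|s|$ proves (3.4). The bound is trivial for $u<|s|$. Then (3.5) follows from $h(\mu)\le|s|^\xi$. Finally, (3.5) and $1<\xi<q$ give

$$\mathbf E_s[\varphi_u(M_\infty)]\le\Theta|s|^\xi\int_0^\infty\min\{y,2u\}^{q-1}y^{-\xi}\,dy\le\Theta|s|^\xi u^{q-\xi}.$$

Thus (3.6) follows from (3.2). ∎

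Let $\mathbb L$ be the subgroup of $\mathbb Z^d$ generated by the support of $p_2$. It is infinite. Walks started in different cosets of $\mathbb L$ never occupy the same site at the same time. By the local limit theorem,

$$|p_n-p_n(\cdot-x)|\to0\qquad\text{for every }x\in\mathbb L. \tag{3.10}$$

**Lemma 3.4.** *Let $\varrho(\delta)=\sup\{N(\mu):|\mu|\le1,\ \|\mu\|_\infty\le\delta\}$. Then $\varrho(\delta)\to0$ as $\delta\to0$.*

*Proof.* Let $|\mu|\le1$. Let $W_n'$ be the field $W_n$ built from times $2,\dots,n+1$, and put $Y=PW_n'$. Then

$$|\mu_{n+1}|=a\langle P\mu,W_n'\rangle+\sum_x\mu(x)(A_1(x)-a)Y(x).$$

Apply (3.1) conditionally on $Y$. The last sum has $L^\xi$ norm at most

$$\Theta\Big\|\Big(\sum_x\mu(x)^2Y(x)^2\Big)^{1/2}\Big\|_{L^\xi}\le\Theta\|\mu\|_{\min\{\xi,2\}}\|W_n\|_{L^\xi}\le\Theta\|\mu\|_\infty^\gamma\|W_n\|_{L^\xi},$$

where $\gamma=\min\{1/2,\,1-1/\xi\}$. For the first inequality, use $\|\cdot\|_2\le\|\cdot\|_\xi$ if $\xi\le2$, and Minkowski's inequality in $L^{\xi/2}$ otherwise.

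Now take the $\ell^\xi$ norm over $n$ with weights $t^n/S_t$, and pass to the limit defining $N$. This gives

$$N(\mu)\le aN(P\mu)+\Theta\|\mu\|_\infty^\gamma.$$

The operator $P$ does not increase $\|\cdot\|_\infty$, and $N(P^n\mu)\le|\mu|N(p_n)$. Iterating, we obtain

$$\varrho(\delta)\le a^nN(p_n)+\Theta n\delta^\gamma.$$

It remains to show that $\inf_na^nN(p_n)=0$. Suppose not. Then $a=1$ and $N(p_n)\ge c$ for all $n$. If $\nu$ is supported in one coset of $\mathbb L$, then (3.3) and (3.10) give

$$N(\nu)\ge N(P^n\nu)\ge|\nu|N(p_n)-o(1),$$

so $N(\nu)\ge c|\nu|$. Apply this to $\mu_n$ under $\mathbf P_{\delta_0}$. Since $a=1$, we have $|\mu_n|=Z_n(0)$, and hence

$$c^\xi\,\mathbf E[Z_n(0)^\xi]\le\mathbf E_{\delta_0}[h(\mu_n)]=1.$$

This contradicts Lemma 3.1. ∎

Call a state $s=(\mu,b)$ *$(v,\delta)$-localized* if $|s|\le v/\delta$ and $\|\mu\|_\infty\ge\delta v$.

**Lemma 3.5.** *Fix a profile $\mu$ and $\varepsilon>0$. There is $\delta\in(0,1)$ such that, whenever $0<\lambda|\mu|\le v$,*

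$$\mathbf P^h_{\lambda\mu}\{T_v<\infty\}=1,\qquad\mathbf P^h_{\lambda\mu}\{s_{T_v}\text{ is }(v,\delta)\text{-localized}\}\ge1-\varepsilon.$$

*Moreover, $\liminf_{u\to\infty}u^\xi\,\mathbf P\{\langle\mu,V\rangle>u\}>0$.*

*Proof.* By scaling, take $\lambda=1$, and write $T=T_v$. On $\{T=\infty\}$, (3.2) gives $\|\mu_n\|_\infty\to0$ a.s. under $\mathbf P_\mu$, so $h(\mu_n)\to0$ by Lemma 3.4. By bounded convergence,

$$\mathbf P^h_\mu\{T>n\}=\mathbf E_\mu[h(\mu_n);T>n]/h(\mu)\to0.$$

Put $\Theta_\mu=\Theta|\mu|^\xi/h(\mu)$, and let $R\ge1$. By (3.6),

$$\mathbf P^h_\mu\{M_T>Rv\}\le\mathbf E_\mu[M_T^\xi;M_T>Rv]/h(\mu)\le\Theta_\mu R^{\xi-q}.$$

By (3.5),

$$\mathbf P^h_\mu\{M_T\le Rv,\ \|\mu_T\|_\infty<\delta v\}\le\frac{(Rv\varrho(\delta))^\xi\,\mathbf P_\mu\{T<\infty\}}{h(\mu)}\le\Theta_\mu R^\xi\varrho(\delta)^\xi.$$

Choose $R$ large, and then $\delta\le1/R$ small. This proves the first assertion.

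Take $\varepsilon=1/2$ and undo the change of measure. Under $\mathbf P_\mu$, the event that $T<\infty$ and $s_T$ is $(v,\delta)$-localized has probability at least $h(\mu)(\delta/v)^\xi/2$. On this event, (2.2) gives $\langle\mu,V\rangle\ge\delta vV^{(T)}(x)$ at an $\mathfrak F_T$-measurable site $x$. Finally, $V(0)$ is not a.s. zero: use (H₁) if $a=1$, and $V\ge\widetilde B_1/2$ if $a<1$. The lower bound follows. ∎

## 4. Examples

### 4.1. The directed polymer

Let $\{\omega(n,x)\}$ be i.i.d. and nonconstant, with $\mathbf E[e^{t\omega}]<\infty$ for all $t>0$. Fix $\beta>0$, and let $\{S_k\}$ be a simple random walk from the origin. The normalized partition function is

$$\mathcal W_n=E_S\prod_{k=1}^n\frac{e^{\beta\omega(k,S_k)}}{\mathbf E[e^{\beta\omega}]}.$$

*Weak disorder* means that $\mathcal W_\infty=\lim\mathcal W_n$ is not a.s. zero. This occurs for $d\ge3$ and small $\beta$ [Comets (2017)]. Let $p^*=\sup\{r:\sup_n\mathbf E[\mathcal W_n^r]<\infty\}$.

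**Corollary 4.1.** *For every $\beta>0$ in the weak disorder phase, there are $C_\beta,C_\beta^*\in(0,\infty)$ such that*

$$\mathbf P\{\mathcal W_\infty>u\}\sim C_\beta u^{-p^*},\qquad\mathbf P\Big\{\sup_n\mathcal W_n>u\Big\}\sim C_\beta^*u^{-p^*}.$$

*Proof.* Take $A_n(x)=e^{\beta\omega(n,x)}/\mathbf E[e^{\beta\omega}]$ and $B=D=0$. Then $\mathcal W_n=\langle p,Z_n\rangle$. Weak disorder gives $m=\mathbf E[Z(0)]>0$. Since $\mathbf E[Z(0)\mid\mathfrak F_n]=mZ_n(0)$, the martingale is uniformly integrable, so (H₁) holds. Also $\mathbf P\{A>1\}>0$, so (H₂) holds, and $\xi=p^*$. Apply Theorem 2.1 with $\mu=p$. ∎

### 4.2. A spatial ARCH(1) process

Let the squared returns satisfy

$$R_n^2(x)=\big(\alpha+\beta\,PR_{n-1}^2(x)\big)\zeta_n(x)^2,$$

where $\alpha>0$, $0<\beta<1$, and the $\zeta_n(x)$ are i.i.d. standard Gaussian. Here $A=\beta\zeta^2$, $B=\alpha\zeta^2$ and $D=0$. After rescaling, both theorems apply in every dimension.

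### 4.3. An arithmetic example

Let $A\in\{1/2,2\}$ with $0<\mathbf P\{A=2\}<1/3$, let $B=0$, and let $D>0$ be constant. For the scalar equation, $V/D$ is a power of two, so (1.2) fails. On $\mathbb Z^d$, Theorem 2.1 shows that (1.2) holds. Spatial averaging removes the periodic oscillation, through the mechanism in step 2 of the next lemma.

## 5. Proof of the tail asymptotics

We first show that a localized state can be steered to a common target.

**Lemma 5.1.** *There is $c_1>0$ with the following property. For all $\delta\in(0,1)$ and $\varepsilon\in(0,c_1/2]$, there are a profile $\phi$ with $\|\phi\|_\infty\ge c_1|\phi|$, and constants $R>1/\delta$ and $\kappa\in(0,1)$, such that every $(1,\delta)$-localized state $s$ satisfies*

$$\mathbf P^h_s\{\mu_n\in\mathcal N\text{ for some }n<T_R\}\ge\kappa,$$

*where $\mathcal N=\{\nu:|\nu-\phi(\cdot-x)|\le\varepsilon|\phi|\text{ for some }x\}$.*

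*Proof.* **Step 1: a ground state.** Choose $a_-$ and $a_+$ in the support of $A$ with $0<a_-<a<a_+$. For a box $\mathcal B$ centered at $0$, let $\alpha=a_+$ on $\mathcal B$ and $\alpha=a_-$ elsewhere. The operator $G\nu=P(\alpha\nu)$ is self-adjoint for the inner product $\langle\nu,\nu'\rangle_\alpha=\sum_x\alpha(x)\nu(x)\nu'(x)$.

Let $\rho^2$ be the norm of $G^2$ on $\ell^2(\mathbb L)$ for this inner product. Test it on the indicator of the intersection of $\mathbb L$ with a slightly smaller box. This shows that $\rho\to a_+$ as $\mathcal B$ grows. Fix $\mathcal B$ such that $\rho>a$.

The operator $G^2$ is a finite-rank perturbation of $a_-^2P^2$, so its essential spectrum lies in $[0,a_-^2]$. It is nonnegative definite, positivity preserving and irreducible on $\mathbb L$. By the Perron–Frobenius theorem [Reed and Simon (1978), Section XIII.12], $\rho^2$ is an isolated simple eigenvalue with a strictly positive unit eigenvector $\psi$. Put $\ell(\nu)=\langle\nu,\psi\rangle_\alpha$ and $\Pi\nu=\ell(\nu)\psi$. For some $\theta<1$,

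$$\rho^{-2n}G^{2n}=\Pi+O(\theta^n)\quad\text{in operator norm on }\ell^2(\mathbb L). \tag{5.1}$$

Since $G^{2n}\delta_0$ vanishes outside a ball of radius $O(n)$, (5.1) shows that $\psi$ decays exponentially. In particular $\psi\in\ell^1$. Set $c_1=\psi(0)/|\psi|$.

**Step 2: adjusting the size.** Choose $z\in\mathbb L\setminus\mathcal B$ so far away that

$$\eta=(a_+-a_-)\psi(z)^2<\varepsilon/8,$$

and note that $\eta>0$. Changing $\alpha(z)$ to $a_+$ replaces $G$ by $G(I+H)$, where $H\nu=(a_+/a_--1)\nu(z)\delta_z$. A direct computation gives $\Pi(I+H)\Pi=(1+\eta)\Pi$.

There are constants $0<\ell_-\le\ell_+$ such that $\ell(\nu)\in[\ell_-,\ell_+]$ for every profile $\nu$ on $\mathbb L$ with $\nu(0)\ge\delta$ and $|\nu|\le1/\delta$. Fix $m$ with $(1+\eta)^m\ell_-\ge\ell_+$. For $0\le k\le m$ and large $n$, put $t=2n(m+1)$ and

$$U_k=G^{2n(m-k)}\big(G^{2n}(I+H)\big)^kG^{2n}.$$

This is the evolution (2.1) over $t$ steps in a deterministic environment with values $a_\pm$. The value $a_+$ is used only on $\mathcal B\cup\{z\}$. By (5.1),

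$$\rho^{-t}U_k=(1+\eta)^k\Pi+O(\theta^n). \tag{5.2}$$

Translate the localized state $s=(\mu,b)$ so that $\mu(0)\ge\delta$. Let $\mathcal S$ be the set of sites in $\mathbb L$ from which the walk can reach $\mathcal B\cup\{z\}$ in at most $t$ steps. Write $\mu=\mu'+\mu''$, where $\mu'$ is the restriction of $\mu$ to $\mathcal S$. Choose $k\le m$ with

$$\ell_+\le(1+\eta)^k\ell(\mu')\le(1+\eta)\ell_+,$$

and put $\phi_0=\rho^t\ell_+\psi$.

The profile $U_k\mu'$ is supported in a ball of radius $O(n)$. Use (5.2) and the Cauchy–Schwarz inequality inside such a ball, and the summability of $\psi$ outside it. Since also $\rho>a$, we can fix $n$, independently of $s$, such that

$$|U_k\mu'-\phi_0|\le\frac\varepsilon4|\phi_0|,\qquad\frac{2a^t}{\delta}\le\frac\varepsilon8|\phi_0|. \tag{5.3}$$

**Step 3: realizing the environment.** Let $\Gamma$ be the finite set of points $(j,x)$, $1\le j\le t$, such that $x$ can be reached from $\mathcal S$ in $j-1$ steps. Let $\Omega_k$ be the event that, at every point of $\Gamma$, $A_j(x)$ lies in a small neighborhood of the value prescribed by $U_k$. Then $\pi_0=\min_{k\le m}\mathbf P(\Omega_k)>0$.

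Write $\mu'_t$ and $\mu''_t$ for the evolutions of $\mu'$ and $\mu''$. Choose the neighborhoods, independently of $s$, so small that the neighborhood of $a_-$ lies below $a$, and so that on $\Omega_k$,

$$|\mu_t'-U_k\mu'|\le\frac\varepsilon8|\phi_0|.$$

A path starting in the support of $\mu''$ meets no point of $\Gamma$ whose prescribed value is $a_+$. Indeed, it either starts outside $\mathbb L$ and misses $\Gamma$, or it cannot reach $\mathcal B\cup\{z\}$. Given $\Omega_k$, the weights along such a path are independent with means at most $a$. Hence $|\mu_t''|\le2a^t/\delta$ with conditional probability at least $1/2$. By (5.3),

$$\mathbf P_s\big\{|\mu_t-\phi_0|\le\tfrac\varepsilon2|\phi_0|\big\}\ge\pi_0/2.$$

Let $\phi$ be the restriction of $\phi_0$ to a finite set containing $0$, chosen so that $|\phi-\phi_0|\le\varepsilon|\phi_0|/4$. Then $\|\phi\|_\infty\ge c_1|\phi|$, and the last event implies $\mu_t\in\mathcal N$.

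Take $R=4/(\delta\pi_0)$. The maximal inequality gives $\mathbf P_s\{T_R<\infty\}\le\pi_0/4$, and therefore

$$\mathbf P_s\{\mu_t\in\mathcal N,\ t<T_R\}\ge\pi_0/4.$$

On this event $h(\mu_t)\ge(c_1|\phi|/2)^\xi$, while $h(\mu)\le\delta^{-\xi}$. The lemma follows from (2.3). ∎

*Proof of Theorem 2.1.* The assertions about $\xi$ and $h$ were proved in Lemmas 3.1 and 3.2.

Let $X(\mu)$ denote either $\langle\mu,V\rangle$ or the value of $M^*$ for the initial state $(\mu,0)$. In both cases, $X$ is increasing, subadditive and homogeneous in $\mu$, its law is translation invariant, and $X\le M^*$.

Fix a Lipschitz function $\chi:[0,\infty)\to[0,1]$ that vanishes on $[0,1]$. Constants may now depend on $\chi$. Put

$$F(\mu)=\mathbf E[\chi(X(\mu))],\qquad\Psi(\mu)=F(\mu)/h(\mu).$$

By (3.4), $F(\mu)\le\Theta_1(h(\mu)+|\mu|^q)$. The bounded function $\overline\Psi=\min\{\Psi,\Theta_1\}$ therefore satisfies

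$$0\le F(\mu)-h(\mu)\overline\Psi(\mu)\le\Theta_1|\mu|^q. \tag{5.4}$$

We will show that $\Psi(\lambda\mu)$ has a limit as $\lambda\downarrow0$ that does not depend on $\mu$. Fix $0<\varepsilon\le\min\{c_1/2,1/4\}$, and fix $v\in(0,\varepsilon]$ with $v^{q-\xi}\le\varepsilon^{q+1}$.

**Step 1: optional stopping.** We claim that, if $|\mu|\le v$ and $T\le T_v$ is a stopping time, then

$$\big|\Psi(\mu)-\mathbf E^h_\mu[\overline\Psi(\mu_T)]\big|\le\Theta\varepsilon\,|\mu|^\xi/h(\mu). \tag{5.5}$$

By Jensen's inequality and (3.6),

$$\mathbf E_\mu[M_T^q]\le\mathbf E_\mu[M_{T_v}^q]\le\Theta\varepsilon^{q+1}|\mu|^\xi.$$

On $\{T=\infty\}$, we have $X(\mu)\le v$, so $\chi(X(\mu))=0$. On $\{T<\infty\}$, let $X'$ be $X(\mu_T)$ computed from the coefficients after time $T$. By (2.2), or by the definition of $M^*$,

$$X'\le X(\mu)\le X'+\max\{v,M_T\}.$$

If $M_T\le\varepsilon$, it follows that $|\chi(X(\mu))-\chi(X')|\le\Theta\varepsilon\mathbf 1_{\{X'>1/2\}}$. Using (3.4) for $X'$, we obtain

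$$\big|F(\mu)-\mathbf E_\mu[F(\mu_T);T<\infty]\big|\le\mathbf P_\mu\{M_T>\varepsilon\}+\Theta\varepsilon\,\mathbf E_\mu[h(\mu_T)+M_T^q;T<\infty].$$

The right side is at most $\Theta\varepsilon|\mu|^\xi$, because $\mathbf E_\mu[h(\mu_T);T<\infty]\le h(\mu)$. Now apply (5.4) to $\mu_T$ and divide by $h(\mu)$. Since $T<\infty$ a.s. under $\mathbf P^h_\mu$ by Lemma 3.5, this proves (5.5).

**Step 2: continuity near the target.** Let $\phi$ and $\mathcal N$ be given by Lemma 5.1, for any $\delta$. We claim that

$$|\Psi(\nu)-\Psi(w\phi)|\le\Theta\sqrt\varepsilon\qquad\text{whenever }w>0\text{ and }\nu/w\in\mathcal N, \tag{5.6}$$

where $\Theta$ does not depend on $\delta$, $\varepsilon$, $\phi$ or $w$.

After a translation, the function $\nu^\circ(x)=|\nu(x)-w\phi(x)|$ has total mass at most $\varepsilon w|\phi|$, and $|X(\nu)-X(w\phi)|\le X(\nu^\circ)$. Hence (3.5) gives

$$|F(\nu)-F(w\phi)|\le\mathbf P\{X(\nu^\circ)>\sqrt\varepsilon\}+\Theta\sqrt\varepsilon\,\mathbf P\{X(w\phi)>1/2\}\le\Theta\sqrt\varepsilon\,(w|\phi|)^\xi.$$

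Also $F(w\phi)\le\Theta(w|\phi|)^\xi$. By (3.3), $N(w\phi)\ge c_1w|\phi|$ and $|N(\nu)-N(w\phi)|\le\varepsilon w|\phi|$. These bounds prove (5.6).

**Step 3: coupling.** Fix two profiles $\mu$ and $\mu'$. Choose $\delta$ from Lemma 3.5, valid for both, and then choose $\phi$, $R$ and $\kappa$ from Lemma 5.1. Choose an integer $I$ with $(1-\kappa^2)^{I/2}\le\varepsilon$, and set

$$w_j=vR^{j-I},\qquad j=0,\dots,I.$$

Let $\lambda|\mu|\le w_0$ and $\lambda'|\mu'|\le w_0$. Run two independent dual sequences with laws $\mathbf P^h_{\lambda\mu}$ and $\mathbf P^h_{\lambda'\mu'}$. For $0\le j<I$, say that a sequence

- is *ready* at stage $j$ if its state at time $T_{w_j}$ is $(w_j,\delta)$-localized;
- *regenerates* at stage $j$ if $\mu_n/w_j\in\mathcal N$ for some $n$ with $T_{w_j}\le n<T_{w_{j+1}}$.

Let $\mathfrak H_j$ be generated by the two sequences, each up to its own time $T_{w_j}$. Readiness at stage $j$ is $\mathfrak H_j$-measurable, and regeneration at stage $j$ is $\mathfrak H_{j+1}$-measurable. If both sequences are ready, then both regenerate with conditional probability at least $\kappa^2$. This follows from Lemma 5.1, scaling and the strong Markov property.

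Let $I'$ count the stages at which both are ready. Lemma 3.5 gives $\mathbf E[I-I']\le2\varepsilon I$, so $\mathbf P\{I'<I/2\}\le4\varepsilon$. Let $\Omega$ be the event that there is no stage at which both regenerate. Successive conditioning on the $\mathfrak H_j$ gives $\mathbf E[(1-\kappa^2)^{-I'};\Omega]\le1$. Thus

$$\mathbf P(\Omega)\le4\varepsilon+(1-\kappa^2)^{I/2}\le5\varepsilon.$$

Stop each sequence at its first regeneration time in a stage where the other also regenerates, or at $T_v$ if there is no such stage. Conditionally on the other sequence, this is a stopping time bounded by $T_v$. So (5.5) applies to each sequence.

Outside $\Omega$, both sequences stop in the same stage $j$. By (5.6), both stopped values of $\overline\Psi$ are then within $\Theta\sqrt\varepsilon$ of $\overline\Psi(w_j\phi)$. Consequently,

$$|\Psi(\lambda\mu)-\Psi(\lambda'\mu')|\le\Theta\sqrt\varepsilon+10\,\Theta_1\varepsilon+\Theta\varepsilon\Big(\frac{|\mu|^\xi}{h(\mu)}+\frac{|\mu'|^\xi}{h(\mu')}\Big)$$

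for all sufficiently small $\lambda$ and $\lambda'$. Since $\varepsilon$ is arbitrary, there is a constant $c(\chi)$, independent of $\mu$, such that

$$\lim_{u\to\infty}u^\xi\,\mathbf E[\chi(X(\mu)/u)]=c(\chi)h(\mu).$$

**Step 4: conclusion.** Let $\chi_\eta$ equal $0$ on $[0,1]$, equal $1$ on $[1+\eta,\infty)$, and be linear in between. Then

$$\chi_\eta(X/u)\le\mathbf 1_{\{X>u\}}\le\chi_\eta((1+\eta)X/u).$$

Hence all limit points of $u^\xi\mathbf P\{X(\mu)>u\}/h(\mu)$ lie between $c(\chi_\eta)$ and $(1+\eta)^\xi c(\chi_\eta)$. As $\eta\downarrow0$, the numbers $c(\chi_\eta)$ increase to a limit. This limit is finite by (3.5) and positive by Lemma 3.5. This proves (i).

For (ii), combine (i) with (2.2) to obtain

$$\frac{\mathbf P\{\langle\mu,V\rangle>u\mid\mathfrak F_n\}}{\mathbf P\{\langle\mu,V\rangle>u\}}\to\frac{h(\mu_n)}{h(\mu)}\qquad\text{a.s.}$$

Both sides have mean one, so Scheffé's lemma gives convergence in $L^1$. ∎

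## 6. Proof of consistency and efficiency

The second-moment decomposition below is standard for particle methods; compare Cérou, Del Moral and Guyader (2011). Lemma 3.3 supplies the bounds that make it uniform in the horizon.

*Proof of Theorem 2.2.* Let $Q_j$ be the sub-Markov kernel that extends a particle through stage $j$ and kills it if it does not survive. Put $Q_{i,j}=Q_{i+1}\cdots Q_j$, with $Q_{j,j}$ the identity. Let $\gamma_0$ be the unit mass at the initial particle. Let $\gamma_j$ give mass $\gamma_{j-1}(1)/K$ to each survivor of stage $j$. Then $\mathcal E_u=\gamma_{J+1}(1)$.

Given the previous stages, $\gamma_j(g)$ is an average of $K$ i.i.d. terms with mean $\gamma_{j-1}(Q_jg)$. Since $V_n(0)>u$ implies $T_u\le n$, it follows that $\mathbf E[\mathcal E_u]=\mathbf P\{V_n(0)>u\}$. For $g,g'\ge0$, the same representation gives

$$\mathbf E[\gamma_j(g)\gamma_j(g')]\le\mathbf E[\gamma_{j-1}(Q_jg)\gamma_{j-1}(Q_jg')]+K^{-1}\mathbf E[\gamma_{j-1}(1)\gamma_{j-1}(Q_j(gg'))].$$

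Iterating, we obtain

$$\mathbf E[\gamma_j(g)\gamma_j(g')]\le\gamma_0(Q_{0,j}g)\gamma_0(Q_{0,j}g')+\frac1K\sum_{i=1}^j\mathbf E\Big[\gamma_{i-1}(1)\,\gamma_{i-1}\big(Q_i(Q_{i,j}g\cdot Q_{i,j}g')\big)\Big]. \tag{6.1}$$

For a particle with current state $s$, set $g_*=|s|^{2\xi}$. Let $i<j\le J$. If $|s|\le v_j$, then (3.5), (3.6) and $q\ge2\xi$ give

$$Q_{i,j}1\le\Theta(|s|/v_j)^\xi,\qquad Q_{i,j}g_*\le\Theta|s|^\xi v_j^\xi.$$

If $|s|>v_j$, these two functions equal $1$ and $g_*$. Thus, for all $i\le j\le J$,

$$Q_{i,j}1\cdot Q_{i,j}g_*\le\Theta g_*.$$

On the support of $\gamma_{i-1}$ we have $|s|\ge v_i/2$, so there $Q_ig_*\le\Theta g_*$ for $i\le J$.

Put $m_j=\mathbf E[\gamma_j(1)\gamma_j(g_*)]$. Then $m_0=1$, and (6.1) gives

$$m_j\le\Theta+\frac\Theta K\sum_{i<j}m_i,\qquad j\le J.$$

Hence $m_j\le\Theta(1+\Theta/K)^J$, which is bounded because $K\ge J$.

Now use (6.1) with $j=J+1$ and $g=g'=1$. For $i\le J$, (3.5) gives $(Q_{i,J+1}1)^2\le\Theta u^{-2\xi}g_*$. For the last term of the sum, use $Q_{J+1}1\le1\le u^{-2\xi}g_*$ on the support of $\gamma_J$. Therefore

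$$\operatorname{Var}(\mathcal E_u)\le\frac{\Theta u^{-2\xi}}K\sum_{i=0}^Jm_i\le\Theta\,\frac{\log u}K\,u^{-2\xi}.$$

Finally, let $a<1$ and $n=K=\lceil(\log u)^2\rceil$. Then

$$\mathbf P\{|V(0)-V_n(0)|>1\}\le\Theta a^n=o(u^{-\xi}).$$

By Theorem 2.1, $\mathbf P\{V(0)>u\pm1\}\sim Cu^{-\xi}$, and so $\mathbf P\{V_n(0)>u\}\sim\mathbf P\{V(0)>u\}$. The relative bias thus tends to zero, and the relative variance is $O(1/\log u)$. The cost is $O(KJn^{d+1})=O((\log u)^{2d+5})$. ∎
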